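\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsthm,amsmath}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SC}{\operatorname{SC}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\GSpin}{\operatorname{GSpin}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix} #1 & #2 \\ #3 & #4\end{smallmatrix}\right)}

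\begin{document}

\title{Special cycles and the hard Lefschetz theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G18, 11F27, 14C25}

\begin{abstract}
We prove that the ring spanned by the cohomology classes of special cycles on a compact orthogonal Shimura variety satisfies Poincar\'e duality, the hard Lefschetz theorem and the Hodge--Riemann relations. As a result, Kudla's comparison isomorphisms hold in cohomology itself, and on individual connected components.
\end{abstract}

\maketitle

\section{Introduction} \label{sect:introduction}

In this paper, we show that a combination of special cycles on a compact orthogonal Shimura variety is homologically trivial as soon as its intersection numbers with all special cycle classes vanish. We use this to compare the special cycles of different Shimura varieties.

Let $F$ be a totally real field of degree $d$, with ring of adeles $\A$. Let $(V,Q)$ be a quadratic space over $F$ of dimension $m+2\ge 3$. We assume that $V$ has signature $(m,2)$ at the real places in a set $\Sigma$, that it is positive definite at the other real places, and that
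$$
1\le e:=|\Sigma|<d.
$$
In particular $V$ is anisotropic. Let $G=\GSpin(V)$, with spinor norm $\nu$. For a neat compact open subgroup $K\subset G(\A_f)$, the Shimura variety $S_K$ is smooth and projective of dimension $me$, and is in general not connected. Put $H^\bullet(S)=\varinjlim_K H^\bullet(S_K,\C)$.

For $1\le n\le m$, a totally positive semidefinite $T\in\Sym_n(F)$, and a Schwartz function $\varphi\in S(V(\A_f)^n)$, one has the class
$$
[Z(T,\varphi)]\in H^{2ne}(S)
$$
of Kudla's weighted special cycle (see Section \ref{sect:preliminaries}). Let $\SC^n(V)$ be the span of these classes, and let $\SC^0(V)=\C\cdot 1$. Then $\SC^\bullet(V)$ is a subring of $H^\bullet(S)$. The top Chern class $c$ of the co-tautological bundle lies in $\SC^1(V)$. Integration over $S_K$, multiplied by a positive constant which makes it independent of $K$, gives a map $\deg: \SC^m(V)\to\C$.

Kudla studies this ring in \cite{Ku4}, where it is denoted by $\SC^\bullet(V)^\natural$. He computes the pairing $\deg(\alpha\beta)$ by the Siegel--Weil formula. His comparison theorems therefore concern the quotient of the ring by the radical of the pairing, and the radical is left undetermined. We will prove in Section \ref{sect:Lefschetz} that it is zero.

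\begin{theorem} \label{theo1.1}
Let $V$ be as above.

(1) \quad For $0\le n\le m$, the pairing $\SC^n(V)\times\SC^{m-n}(V)\to\C$, $(\alpha,\beta)\mapsto\deg(\alpha\beta)$, is nondegenerate.

(2) \quad For $0\le n\le m/2$, multiplication by $c^{m-2n}$ is an isomorphism $\SC^n(V)\to\SC^{m-n}(V)$.

(3) \quad If $0\le n\le m/2$ and $\alpha\in\SC^n(V)$ is nonzero with $c^{m-2n+1}\alpha=0$, then
$$
(-1)^{e(m-n)}\deg(c^{m-2n}\alpha\bar\alpha)>0.
$$
\end{theorem}

In the introduction of \cite{Ku4}, Kudla raises the problem of refining his results to the special cycle rings of the individual connected components. He expects this to require a Siegel--Weil formula twisted by characters of the spinor norm. Theorem \ref{theo1.1} allows us to solve the problem without such a formula.

Let $X=\Gamma\backslash D^+$ be the neutral component of $S_K$. The other components are obtained by conjugating $K$. A totally positive definite subspace $U\subset V$ of dimension $r$ defines a connected cycle $Z(U)_\Gamma$ of codimension $re$ on $X$. Let $R^n(X)\subset H^{2ne}(X,\C)$ be the span of all the classes $c^{n-r}[Z(U)_\Gamma]$ with $0\le r\le n$. Put
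$$
K^\flat=\{k\in K:\ \nu(k)\in F^\times_+\},
$$
where $F_+^\times$ is the group of totally positive elements of $F$. The next theorem is proved in Section \ref{sect:components}.

\begin{theorem} \label{theo1.2}
The space $R^\bullet(X)$ is a subring of $H^\bullet(X,\C)$, and restriction to the neutral component gives an isomorphism of graded rings
$$
\SC^\bullet(V)^{K^\flat}\cong R^\bullet(X).
$$
The three assertions of Theorem \ref{theo1.1} hold for $R^\bullet(X)$, with $\int_X$ in place of $\deg$.
\end{theorem}

All classes in $R^\bullet(X)$ are algebraic, so we obtain the following case of Grothendieck's standard conjecture on numerical equivalence.

\begin{corollary} \label{cor1.3}
In every codimension, a linear combination of the cycles $Z(U)_\Gamma$ which is numerically trivial on $X$ is homologically trivial.
\end{corollary}

Now let $V'$ be a second space satisfying our assumptions, and suppose that we are given an isometry $V(\A_f)\cong V'(\A_f)$. We use it to identify Schwartz functions and finite adelic groups. The numbers of indefinite places of $V$ and $V'$ have the same parity, but they need not be equal. So the two Shimura varieties may have different dimensions. We will prove the following two theorems in Section \ref{sect:comparison}.

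\begin{theorem} \label{theo1.4}
The rule $[Z_V(T,\varphi)]\mapsto[Z_{V'}(T,\varphi)]$ defines a $G(\A_f)$-equivariant isomorphism of graded rings $\SC^\bullet(V)\cong\SC^\bullet(V')$. If $X$ and $X'$ are the neutral components of the two Shimura varieties at the same neat level, it induces an isomorphism $R^\bullet(X)\cong R^\bullet(X')$.
\end{theorem}

When $e$ is even, there is a totally positive definite space $V_0$ with $V_0(\A_f)\cong V(\A_f)$. We fix such an isometry, and define the weighted representation numbers
\begin{equation} \label{eq:rep}
r(T,\varphi;h)=\sum_{x\in V_0^n,\ Q(x)=T}\varphi(h^{-1}x),\qquad h\in O(V_0)(\A_f).
\end{equation}

\begin{theorem} \label{theo1.5}
Assume that $e$ is even, and let $(T_i,\varphi_i)$ be finitely many pairs of genus $n$, with $1\le n\le m$. If
$$
\sum_i r(T_i,\varphi_i;h)=0\quad\text{for all } h\in O(V_0)(\A_f),
$$
then $\sum_i[Z(T_i,\varphi_i)]=0$ in $H^{2ne}(S)$. The converse holds when $n\le m/2$.
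\end{theorem}

For example, let $\varphi$ be the characteristic function of $\hat L_0^n$ for a lattice $L_0\subset V_0$, and let $n\le m/2$. Then $\sum a_i[Z(T_i,\varphi)]=0$ if and only if $\sum a_i r_L(T_i)=0$ for every lattice $L$ in the genus of $L_0$. Here $r_L(T)$ is the number of representations of $T$ by $L$.

Let us describe the closest earlier work. When $e=1$ and $n<(m+1)/3$, the results of Bergeron, Millson and Moeglin (\cite{BMM}, see also \cite{BLMM}) show that $R^n(X)$ is all of $H^{n,n}(X)$. This gives the duality between $R^n(X)$ and $R^{m-n}(X)$ in that range, and it rests on Arthur's classification. Over $\Q$, Bruinier and Zuffetti \cite{BZ} match the Lefschetz decomposition of the Kudla--Millson theta class with its decomposition into Eisenstein, Klingen and cuspidal parts. The principle that cusp forms lift to primitive classes, which is central below, is found in their work. The description of the Kudla--Millson form by creation operators is from \cite{KM1} and \cite{KM2}. Its relation to the pluriharmonic polynomials of \cite{KV} is used in \cite{BMM}.

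We prove primitivity pointwise, at each place of $\Sigma$ separately, and in every genus. Above the middle degree this forces the lifts of cusp forms to vanish. We then replace the decomposition into Klingen Eisenstein series by a duality argument which needs no convergence hypothesis. Thus there is no restriction on the codimension, the level, or $e$. We do not treat Chow groups or noncompact varieties.

The plan of the paper is the following. Section \ref{sect:preliminaries} recalls the special cycles, their generating series, and Kudla's degree formula. Section \ref{sect:local} contains a calculation at a real place and its consequence for theta lifts. In Section \ref{sect:Lefschetz} we decompose the ring of special cycles and prove Theorem \ref{theo1.1}. In Section \ref{sect:components} we pass to a connected component and prove Theorem \ref{theo1.2}. Section \ref{sect:comparison} gives the proofs of Theorems \ref{theo1.4} and \ref{theo1.5}.

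\section{Preliminaries and the Kudla--Millson theta series} \label{sect:preliminaries}

We follow \cite{Ku1} and \cite{Ku3}; a summary is given in \cite[Sections 1 and 2]{Ku4}. For $\sigma\in\Sigma$, let $D_\sigma$ be the Hermitian domain of oriented negative $2$-planes in $V_\sigma$. Put $D=\prod_{\sigma\in\Sigma}D_\sigma$, and fix a connected component $D^+$. Its stabilizer in $G(F)$ is $G(F)_+=\nu^{-1}(F_+^\times)$. One has
$$
S_K=G(F)\backslash D\times G(\A_f)/K.
$$
For $g\in G(\A_f)$ put $\Gamma_g=G(F)_+\cap gKg^{-1}$. The map $z\mapsto[z,g]$ identifies $\Gamma_g\backslash D^+$ with a connected component of $S_K$, and every component arises in this way. We always take $K$ neat, so that the image of $\Gamma_g$ in $\SO(V)$ acts freely on $D^+$.

Let $\eta_\sigma$ be the invariant K\"ahler form on $D_\sigma$ which represents the first Chern class of the tautological line bundle. It gives a closed form on $S_K$, and
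\begin{equation} \label{eq:c}
c=(-1)^e\prod_{\sigma\in\Sigma}[\eta_\sigma].
\end{equation}

For a totally positive definite subspace $U\subset V$, let $D_U^+$ be the set of $z\in D^+$ with $z_\sigma\perp U$ for all $\sigma\in\Sigma$. For $\Gamma=\Gamma_g$, let $\Gamma_U$ be the pointwise stabilizer of $U$. The cycle $Z(U)_\Gamma$ is the push-forward of the fundamental cycle under $\Gamma_U\backslash D_U^+\to\Gamma\backslash D^+$.

For $x\in V^n$ write $Q(x)=\frac12((x_j,x_l))\in\Sym_n(F)$, and let $U(x)$ be the span of the entries of $x$. Since $V$ is anisotropic, $U(x)$ is nondegenerate of dimension $\rank Q(x)$. The weighted class attached to $T\ge0$ and a $K$-invariant $\varphi$ is given by
\begin{equation} \label{eq:weighted}
[Z(T,\varphi)]\big|_{\Gamma_g\backslash D^+}
=c^{\,n-\rank T}\sum_{\substack{x\in\Gamma_g\backslash V^n\\ Q(x)=T}}\varphi(g^{-1}x)\,[Z(U(x))_{\Gamma_g}].
\end{equation}
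These classes are compatible with change of level, and the map $\varphi\mapsto[Z(T,\varphi)]$ is $G(\A_f)$-equivariant. They satisfy the product formula \cite[Proposition 5.2]{Ku3}
\begin{equation} \label{eq:product}
[Z(T_1,\varphi_1)]\,[Z(T_2,\varphi_2)]=\sum_{T=\mat{T_1}{*}{*}{T_2}\ge0}[Z(T,\varphi_1\otimes\varphi_2)].
\end{equation}

Write $\SC^n_K=\SC^n(V)^K$. Averaging over $K$ shows that it is spanned by the $[Z(T,\varphi)]$ with $\varphi$ invariant under $K$. It is a subspace of $H^{2ne}(S_K,\C)$, hence finite dimensional. It consists of classes of Hodge type $(ne,ne)$ and is stable under complex conjugation.

\begin{lemma} \label{lem:singular}
For $1\le n\le m$, the classes $[Z(T,\varphi)]$ with $\det T=0$ and $\varphi\in S(V(\A_f)^n)^K$ span $c\cdot\SC^{n-1}_K$.
\end{lemma}
\begin{proof}
For $a\in\GL_n(F)$ one has $U(xa)=U(x)$. So (\ref{eq:weighted}) gives
$$
[Z(T,\varphi)]=[Z({}^taTa,\varphi_a)],\qquad \varphi_a(x)=\varphi(xa^{-1}).
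$$
We may therefore assume that a singular $T$ has the form $\diag(T',0)$. As $V$ is anisotropic, $Q(x)=T$ then forces $x_n=0$. Hence
$$
[Z(T,\varphi)]=c\,[Z(T',\varphi')],\qquad \varphi'(y)=\varphi(y,0),
$$
where the right side means $\varphi(0)c$ if $n=1$. Every $K$-invariant $\varphi'$ arises from some $K$-invariant $\varphi$.
\end{proof}

Put $\kappa=\frac m2+1$. Let $\Sp_n$ be the symplectic group of rank $n$, and let $G'_\A$ be the metaplectic cover of $\Sp_n(\A)$. It acts on $S(V(\A)^n)$ by the Weil representation $\omega$, formed with the additive character which is $e^{2\pi it}$ at each real place. This action commutes with the linear action of $G(\A)$. Let
$$
\varphi_\infty=\bigotimes_{\sigma\in\Sigma}\varphi_{KM,\sigma}\otimes\bigotimes_{\sigma\notin\Sigma}\varphi_{0,\sigma}.
$$
Here $\varphi_{KM,\sigma}$ is the Kudla--Millson Schwartz function on $V_\sigma^n$, which takes values in $(n,n)$-forms on $D_\sigma$ and is written out in (\ref{eq:KM}), and $\varphi_{0,\sigma}$ is the Gaussian. For $\varphi\in S(V(\A_f)^n)^K$ and $g'\in G'_\A$, define a differential form on $S_K$ by
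\begin{equation} \label{eq:theta}
\theta(g',\varphi)(z,g)=\sum_{x\in V^n}\omega(g')\big(\varphi_\infty(z)\otimes\varphi(g^{-1}\,\cdot\,)\big)(x).
\end{equation}
For $\tau=u+iv$ in the product of $d$ Siegel half spaces of genus $n$, let $g'_\tau$ be the usual element of the archimedean Siegel parabolic which sends $i1_n$ to $\tau$. Put $q^T=\exp(2\pi i\sum_\sigma\tr(\sigma(T)\tau_\sigma))$. The following theorem is due to Kudla and Millson \cite{KM2}. For this form of it, see \cite[Section 5.3]{Ku3} or \cite[Section 2.2]{Ku4}.

\begin{theorem} \label{theo:KM}
The form $\theta(g',\varphi)$ is closed. As a function of $g'$, it is left $\Sp_n(F)$-invariant and has scalar weight $\kappa$ at every real place. Its cohomology class satisfies
$$
[\theta(g'_\tau,\varphi)]=\prod_\sigma(\det v_\sigma)^{\kappa/2}\sum_{T\ge0}[Z(T,\varphi)]\,q^T.
$$
\end{theorem}

For $g'_f$ in the finite part of $G'_\A$, one has
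\begin{equation} \label{eq:cusps}
\theta(g'_\tau g'_f,\varphi)=\theta(g'_\tau,\omega(g'_f)\varphi),
\end{equation}
and $\omega(g'_f)\varphi$ is again $K$-invariant. By the Iwasawa decomposition and the uniqueness of Fourier coefficients, it follows that
\begin{equation} \label{eq:span}
\SC^n_K=\operatorname{span}\{[\theta(g',\varphi)]:\ g'\in G'_\A,\ \varphi\in S(V(\A_f)^n)^K\}.
\end{equation}

The rest of this section is needed only in Section \ref{sect:comparison}. For $\varphi\in S(V(\A_f)^m)$, consider the Siegel Eisenstein series of genus $m$ whose section is $g'\mapsto\omega(g')\varphi(0)$ at the finite places and is the normalized weight $\kappa$ section at each real place. Let $E(\tau,\varphi)$ be its value at $s=\frac12$, written as a classical form of weight $\kappa$. It depends only on $V(\A_f)$ and $\varphi$. This is the instance of Kudla's matching principle \cite[Section 4]{Ku2} which underlies part (2) of the next theorem.

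\begin{theorem}[{\cite[Proposition 2.2 and Theorem B]{Ku4}}] \label{theo:Kudla}
With the normalization of $\deg$ used there, the following hold.

(1) \quad For $\varphi\in S(V(\A_f)^m)$,
$$
\sum_{T\ge0}\deg[Z(T,\varphi)]\,q^T=2(-1)^{me}E(\tau,\varphi).
$$

(2) \quad For $V$ and $V'$ as in Theorem \ref{theo1.4}, the rule $[Z_V(T,\varphi)]\mapsto[Z_{V'}(T,\varphi)]$ defines an isometric ring isomorphism between the quotients of $\SC^\bullet(V)$ and $\SC^\bullet(V')$ by the radicals of their intersection pairings.
\end{theorem}

\section{Contraction of the Kudla--Millson form} \label{sect:local}

\subsection{The calculation at a real place}
Fix $\sigma\in\Sigma$ and $z\in D_\sigma$. We drop $\sigma$ from the notation in this subsection. Choose an orthogonal basis $v_1,\dots,v_{m+2}$ of the real quadratic space such that $v_{m+1},v_{m+2}$ span $z$, and
$$
(v_k,v_k)=\epsilon_k=\begin{cases}1&\text{if } k\le m,\\-1&\text{if } k>m.\end{cases}
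$$
Write $x_j=\sum_kx_{kj}v_k$ for $1\le j\le n$, and $\partial_{kj}=\partial/\partial x_{kj}$. Put
$$
\varphi_0=\exp\Big(-\pi\sum_{k,j}x_{kj}^2\Big),\qquad
A_{kj}=x_{kj}-\frac1{2\pi}\partial_{kj},\qquad
B_{kj}=x_{kj}+\frac1{2\pi}\partial_{kj}.
$$
The $A_{kj}$ commute with each other, and $B_{kj}\varphi_0=0$. Let $\mathcal F$ be the space of functions obtained by applying to $\varphi_0$ a polynomial in the $A_{kj}$ with $k\le m$. It is preserved by the operators
$$
R_{jl}=\sum_{k=1}^mA_{kj}A_{kl},\qquad 1\le j,l\le n.
$$
For $b\in\Sym_n(\R)$, let
$$
Y(b)=\begin{pmatrix}b&ib\\ib&-b\end{pmatrix}\in\operatorname{Lie}(\Sp_n(\R))\otimes\C.
$$
These are the raising operators. Their complex conjugates $\overline{Y(b)}$ annihilate the automorphic forms attached to holomorphic modular forms.

\begin{lemma} \label{lem:raising}
For all $j$ and $l$ there is $b\in\Sym_n(\R)$ such that $Y_{jl}=Y(b)$ satisfies $\omega(Y_{jl})\psi=R_{jl}\psi$ for every $\psi\in\mathcal F$.
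\end{lemma}
\begin{proof}
The derived Weil representation is given by
\begin{align*}
\omega\mat0b00&=\pi i\sum_{k,j,l}\epsilon_kb_{jl}\,x_{kj}x_{kl},\\
\omega\mat00b0&=\frac i{4\pi}\sum_{k,j,l}\epsilon_kb_{jl}\,\partial_{kj}\partial_{kl},\\
\omega\mat b00{-b}&=\sum_{k,j,l}b_{jl}\,x_{kj}\partial_{kl}+\frac{m+2}2\tr b.
\end{align*}
Expanding the products $A_{kj}A_{kl}$ and $B_{kj}B_{kl}$, one finds
$$
\omega(Y(b))=-\pi\sum_{j,l}b_{jl}R_{jl}+\pi\sum_{j,l}b_{jl}\sum_{k>m}B_{kj}B_{kl}.
$$
For $k>m$, the operator $B_{kl}$ commutes with the operators used to define $\mathcal F$ and kills $\varphi_0$. So it kills $\mathcal F$. Now take $b=-\frac1{2\pi}(E_{jl}+E_{lj})$, where the $E_{jl}$ are the matrix units.
\end{proof}

The tangent space at $z$ is $\operatorname{Hom}(z,z^\perp)$. Our basis gives an orthogonal basis of the cotangent space, consisting of vectors $\zeta_{k\mu}$ of equal length, with $1\le k\le m$ and $\mu=m+1,m+2$. By its definition (\cite{KM1}, \cite{KM2}), the value of the Kudla--Millson form at $z$ is
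\begin{equation} \label{eq:KM}
\varphi_{KM}(z)=C\prod_{j=1}^n\prod_{\mu=m+1}^{m+2}\Big(\sum_{k=1}^mA_{kj}\,\zeta_{k\mu}\Big)\,\varphi_0
\end{equation}
for a nonzero constant $C$. The product is taken in the exterior algebra with coefficients in the commutative ring $\C[A_{kj}]$. Let $\Lambda$ be the adjoint of exterior multiplication by the K\"ahler form.

\begin{proposition} \label{prop:local}
There are elements $\psi_{jl}\in\mathcal F\otimes\bigwedge^{2n-2}T_z^*$ such that
$$
\Lambda\,\varphi_{KM}(z)=\sum_{j,l=1}^n\omega(Y_{jl})\,\psi_{jl}.
$$
\end{proposition}
\begin{proof}
After interchanging $v_{m+1}$ and $v_{m+2}$ if necessary, the forms $\xi_k=\zeta_{k,m+1}+i\zeta_{k,m+2}$ are a basis of the $(1,0)$-forms at $z$. Put
$$
a_j=\sum_{k=1}^mA_{kj}\,\xi_k,\qquad a'_j=\sum_{k=1}^mA_{kj}\,\bar\xi_k.
$$
Then
$$
a_ja'_j=-2i\Big(\sum_kA_{kj}\,\zeta_{k,m+1}\Big)\Big(\sum_kA_{kj}\,\zeta_{k,m+2}\Big).
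$$
So $\varphi_{KM}(z)$ is a constant multiple of $a_1\cdots a_na'_1\cdots a'_n\varphi_0$.

Let $\iota_k$ and $\bar\iota_k$ be the interior products dual to the basis $\xi_k,\bar\xi_k$. Then $\Lambda$ is a constant multiple of $\sum_k\iota_k\bar\iota_k$. The interior products are antiderivations, and
$$
\iota_ka_j=\bar\iota_ka'_j=A_{kj},\qquad \iota_ka'_j=\bar\iota_ka_j=0.
$$
Therefore
$$
\sum_{k=1}^m\iota_k\bar\iota_k\,(a_1\cdots a_na'_1\cdots a'_n)
=\sum_{j,l}\pm R_{jl}\;a_1\cdots\widehat{a_j}\cdots a_n\,a'_1\cdots\widehat{a'_l}\cdots a'_n,
$$
where a hat marks an omitted factor. Apply both sides to $\varphi_0$ and use Lemma \ref{lem:raising}.
\end{proof}

\subsection{Lifts of cusp forms}
Give $S_K$ the K\"ahler form $\eta=\sum_{\sigma\in\Sigma}\eta_\sigma$. Let $L_\sigma$ be exterior multiplication by $\eta_\sigma$, and let $\Lambda_\sigma$ be its pointwise adjoint.

By a \emph{holomorphic cusp form} we mean a smooth function $f$ on $\Sp_n(F)\backslash G'_\A$ with the following properties. It transforms as $\omega$ does under the kernel of $G'_\A\to\Sp_n(\A)$, and it has weight $\kappa$ at each real place. Moreover, for every $g'_f$, the function
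$$
\tau\mapsto\prod_\sigma(\det v_\sigma)^{-\kappa/2}f(g'_\tau g'_f)
$$
is holomorphic, and its Fourier expansion is supported on totally positive definite $T$. These are the adelic forms of the classical Hilbert--Siegel cusp forms. They are rapidly decreasing, and they are killed by the operators $\overline{Y(b)}$ at each real place.

\begin{proposition} \label{prop:global}
Let $1\le n\le m$, let $\varphi\in S(V(\A_f)^n)^K$, and let $f$ be a holomorphic cusp form. Then
$$
\theta(f,\varphi)=\int_{\Sp_n(F)\backslash\Sp_n(\A)}\theta(g',\varphi)\,\overline{f(g')}\,dg'
$$
is a smooth closed form on $S_K$, its class lies in $\SC^n_K$, and $\Lambda_\sigma\theta(f,\varphi)=0$ for all $\sigma\in\Sigma$.
\end{proposition}
\begin{proof}
The theta series (\ref{eq:theta}) and its derivatives have moderate growth in $g'$, uniformly on the compact manifold $S_K$. So the integral converges and defines a smooth closed form, whose class is
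\begin{equation} \label{eq:class}
[\theta(f,\varphi)]=\int[\theta(g',\varphi)]\,\overline{f(g')}\,dg'.
\end{equation}
By (\ref{eq:span}), the integrand takes values in the finite dimensional space $\SC^n_K$. Hence the class lies in that space.

Fix a point $(z,g)$ and a place $\sigma\in\Sigma$. The operator $\Lambda_\sigma$ acts only on the factor $\varphi_{KM,\sigma}(z_\sigma)$ of $\varphi_\infty(z)$. By Proposition \ref{prop:local},
$$
\Lambda_\sigma\theta(g',\varphi)(z,g)=\sum_{j,l}(Y_{jl}\Theta_{jl})(g').
$$
Here $\Theta_{jl}$ is the theta series obtained from (\ref{eq:theta}) on replacing that factor by $\psi_{jl}$, and $Y_{jl}$ acts by right differentiation at the place $\sigma$. Since $f$ is rapidly decreasing, we may integrate by parts:
$$
\int(Y_{jl}\Theta_{jl})\,\bar f\,dg'=-\int\Theta_{jl}\,(Y_{jl}\bar f)\,dg'.
$$
The function $Y_{jl}\bar f$ is the complex conjugate of $\overline{Y_{jl}}f$, which is zero.
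\end{proof}

\section{Primitive classes and the intersection pairing} \label{sect:Lefschetz}

We first recall the Hodge theory that we need. Locally $S_K$ is a product of K\"ahler manifolds of dimension $m$, indexed by $\Sigma$. The operator $H_\sigma=[L_\sigma,\Lambda_\sigma]$ acts by $p-m$ on forms of degree $p$ along $D_\sigma$. The triples $(L_\sigma,\Lambda_\sigma,H_\sigma)$ give commuting actions of $\mathfrak{sl}_2$ on differential forms.

The Laplacian is locally the sum of the Laplacians of the factors. By the K\"ahler identities on each factor, it commutes with all these operators, and so does the harmonic projection. Thus $\mathfrak{sl}_2^{\,\Sigma}$ acts on $H^\bullet(S_K,\C)$ through harmonic forms. If a closed form is killed by $\Lambda_\sigma$, or is an eigenvector of $H_\sigma$, then its class satisfies the same equation.

The forms (\ref{eq:theta}) have degree $2n$ along each $D_\sigma$. So by (\ref{eq:span}), each $H_\sigma$ acts on $\SC^n_K$ by $2n-m$. This is also true for $n=0$. Define
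$$
P^n_K=\{\alpha\in\SC^n_K:\ \Lambda_\sigma\alpha=0\text{ for all }\sigma\in\Sigma\}.
$$
This space is stable under complex conjugation, and $P^0_K=\C\cdot1$.

\begin{proposition} \label{prop:step}
For $1\le n\le m$, one has $\SC^n_K=P^n_K+c\cdot\SC^{n-1}_K$.
\end{proposition}
\begin{proof}
Both summands lie in $\SC^n_K$. Let $\ell$ be a linear form on $\SC^n_K$ which vanishes on both. We must show that $\ell=0$.

Fix $\varphi\in S(V(\A_f)^n)^K$ and put $f(g')=\ell([\theta(g',\varphi)])$. By Theorem \ref{theo:KM} and (\ref{eq:cusps}), $f$ is left $\Sp_n(F)$-invariant of weight $\kappa$, and
\begin{equation} \label{eq:f}
\prod_\sigma(\det v_\sigma)^{-\kappa/2}f(g'_\tau g'_f)=\sum_{T\ge0}\ell\big([Z(T,\omega(g'_f)\varphi)]\big)\,q^T.
\end{equation}
The terms with $\det T=0$ vanish by Lemma \ref{lem:singular}. So $f$ is a holomorphic cusp form. Proposition \ref{prop:global} now gives $[\theta(f,\varphi)]\in P^n_K$. By (\ref{eq:class}),
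$$
0=\ell([\theta(f,\varphi)])=\int|f(g')|^2\,dg'.
$$
Hence $f=0$, and (\ref{eq:f}) shows that $\ell([Z(T,\varphi)])=0$ for all $T$. Since $\varphi$ was arbitrary, $\ell=0$.
\end{proof}

\begin{proposition} \label{prop:decomposition}
The spaces $P^r_K$ have the following properties.

(1) \quad If $r>m/2$, then $P^r_K=0$. If $\alpha\in P^r_K$ is nonzero and $j\ge0$, then $c^j\alpha\ne0$ if and only if $j\le m-2r$.

(2) \quad For $0\le n\le m$,
$$
\SC^n_K=\bigoplus_{0\le r\le\min(n,\,m-n)}c^{\,n-r}P^r_K.
$$

(3) \quad For $n\le m/2$, the space $P^n_K$ is the kernel of $c^{m-2n+1}$ on $\SC^n_K$.

(4) \quad If $\alpha\in P^r_K$ is nonzero, then $(-1)^{e(m-r)}\deg(c^{m-2r}\alpha\bar\alpha)>0$.
\end{proposition}
\begin{proof}
(1) \quad A nonzero $\alpha\in P^r_K$ is a lowest weight vector of weight $2r-m$ for each copy of $\mathfrak{sl}_2$, in a finite dimensional representation. As $\Sigma$ is not empty, this forces $2r\le m$. The class $\alpha$ generates the irreducible representation
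\begin{equation} \label{eq:irreducible}
\bigotimes_{\sigma\in\Sigma}\Sym^{m-2r}(\C^2).
\end{equation}
So $\prod_\sigma L_\sigma^{j_\sigma}\alpha\ne0$ exactly when $j_\sigma\le m-2r$ for all $\sigma$. Now use (\ref{eq:c}).

(2) \quad Proposition \ref{prop:step} and induction give $\SC^n_K=\sum_{r\le n}c^{n-r}P^r_K$. By (1), the terms with $n-r>m-2r$, that is with $r>m-n$, are zero. The sum is direct because the representations (\ref{eq:irreducible}) are pairwise non-isomorphic.

(3) \quad By (1), $c^{m-2n+1}$ kills $P^n_K$. For $r<n$ one has $m-n-r+1\le m-2r$. So $c^{m-2n+1}$ maps $c^{n-r}P^r_K$ injectively to the summand of $\SC^{m-n+1}_K$ indexed by $r$.

(4) \quad The class $\alpha$ has type $(re,re)$ and is killed by $\sum_\sigma\Lambda_\sigma$. So it is primitive for $\eta$, and the classical Hodge--Riemann relations give
$$
(-1)^{re}\int_{S_K}\eta^{(m-2r)e}\alpha\bar\alpha>0.
$$
Expand $\eta^{(m-2r)e}=(\sum_\sigma\eta_\sigma)^{(m-2r)e}$. By the proof of (1), the only monomial which does not kill $\alpha$ is $\prod_\sigma\eta_\sigma^{m-2r}$. It has a positive coefficient, and its class is $(-1)^{em}c^{m-2r}$.
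\end{proof}

{\bf Proof of Theorem \ref{theo1.1}}: For $r\le m/2$, let $P^r$ be the kernel of $c^{m-2r+1}$ on $\SC^r(V)$. By Proposition \ref{prop:decomposition}(3), it is the union of the $P^r_K$. Hence
\begin{equation} \label{eq:decomposition}
\SC^n(V)=\bigoplus_{0\le r\le\min(n,\,m-n)}c^{\,n-r}P^r,
\end{equation}
and $c^{n-r}$ is injective on $P^r$ for each $r$ in this sum. Comparing (\ref{eq:decomposition}) for $n$ and for $m-n$ proves (2). Assertion (3) is Proposition \ref{prop:decomposition}(4).

To prove (1), let $\alpha=\sum_rc^{n-r}\alpha_r$ be a nonzero element of $\SC^n(V)$, with $\alpha_r\in P^r$. Choose $s$ with $\alpha_s\ne0$, and put
$$
\beta=c^{m-n-s}\bar\alpha_s\in\SC^{m-n}(V).
$$
If $r\ne s$, then $m-r-s>m-2\max(r,s)$, and so $c^{m-r-s}\alpha_r\bar\alpha_s=0$. Therefore
$$
\deg(\alpha\beta)=\deg(c^{m-2s}\alpha_s\bar\alpha_s)\ne0.
$$
This holds for every $n$, so the pairing is nondegenerate on both sides. \qed

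\begin{remark} \label{rem:invariants}
The action of $G(\A_f)$ fixes $c$ and commutes with complex conjugation. So it preserves each $P^r$. If $\alpha$ is fixed by a subgroup $J\subset G(\A_f)$, then so are the classes $\alpha_r$ and $\beta$ in the proof above. Thus Theorem \ref{theo1.1} also holds for the ring $\SC^\bullet(V)^J$.
\end{remark}

\section{Connected components and connected cycles} \label{sect:components}

Fix $K$, and put $\Gamma=G(F)_+\cap K$ and $X=\Gamma\backslash D^+$. For an open normal subgroup $K'$ of $K$, put $\Gamma'=G(F)_+\cap K'$. Then $\Gamma'\backslash D^+$ is a finite Galois cover of $X$, whose group is a quotient of $\Gamma$. Let
$$
\mathcal H=\varinjlim_{K'}H^\bullet(\Gamma'\backslash D^+,\C),
$$
so that $\mathcal H^\Gamma=H^\bullet(X,\C)$. Restriction to the neutral components gives a $\Gamma$-equivariant ring homomorphism
$$
\rho:\SC^\bullet(V)\to\mathcal H.
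$$

\begin{lemma} \label{lem:injective}
The map $\rho$ is injective.
\end{lemma}
\begin{proof}
Theorem \ref{theo1.1}(2) with $n=0$ says that
\begin{equation} \label{eq:top}
\SC^m(V)=\C\,c^m.
\end{equation}
Let $\alpha\in\SC^n(V)$ be nonzero. By Theorem \ref{theo1.1}(1) and (\ref{eq:top}), there is $\beta\in\SC^{m-n}(V)$ with $\alpha\beta=c^m$. The class $c^m$ is represented, up to sign, by a volume form. So $\rho(\alpha)\rho(\beta)\ne0$.
\end{proof}

For $e=1$, the equality (\ref{eq:top}) also follows from the transitivity of the Galois action on the components, as in \cite[Section 10.2]{Li}.

To find the image of $\rho$ we use two classical facts. Let $W$ be a nondegenerate quadratic space over $F$ of dimension at least $3$, which has signature $(\dim W-2,2)$ at some real place.
\begin{enumerate}
\item[(a)] The group $\nu(\GSpin(W)(F))$ consists of the elements of $F^\times$ which are positive at the real places where $W$ is definite \cite[101:8]{OM}.
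\item[(b)] The group $\Spin(W)(F)$ is dense in $\Spin(W)(\A_f)$ \cite[Theorem 7.12]{PR}.
\end{enumerate}
Put $K^1=K\cap\Spin(V)(\A_f)$. It is a normal subgroup of $K$.

\begin{lemma} \label{lem:flat}
One has $K^\flat=\Gamma K^1$ and $\SC^\bullet(V)^\Gamma=\SC^\bullet(V)^{K^\flat}$.
\end{lemma}
\begin{proof}
Clearly $\Gamma K^1\subset K^\flat$. Let $k\in K^\flat$. By (a), there is $\gamma\in G(F)_+$ with $\nu(\gamma)=\nu(k)$. By (b), we can write $\gamma^{-1}k=\delta k_1$ with $\delta\in\Spin(V)(F)$ and $k_1\in K^1$. Then $\gamma\delta=kk_1^{-1}$ lies in $\Gamma$, so $k\in\Gamma K^1$.

By (b) again, $\Gamma\cap K^1$ is dense in $K^1$. Every class has an open stabilizer in $G(\A_f)$. So a class fixed by $\Gamma$ is fixed by $K^1$, and hence by $K^\flat$.
\end{proof}

\begin{lemma} \label{lem:orbit}
Let $U\subset V$ be totally positive definite of dimension $r$, with $1\le r\le m-1$. Let $x\in V^r$ be a basis of $U$, and put $T=Q(x)$. Then there is $\varphi\in S(V(\A_f)^r)$ such that
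$$
\rho([Z(T,\varphi)])=[Z(U)_\Gamma].
$$
\end{lemma}
\begin{proof}
The space $W=U^\perp$ has dimension at least $3$. It has signature $(m-r,2)$ at the places of $\Sigma$ and is definite at the other real places. So (a) and (b) apply to it. The stabilizers of $x$ in $G$ and in $\Spin(V)$ are $\GSpin(W)$ and $\Spin(W)$.

Let $\Omega_T$ be the variety of $r$-tuples $y$ with $Q(y)=T$. It is a homogeneous space for $\Spin(V)$ with connected stabilizer. By Lang's theorem and Hensel's lemma, the orbit map $\Spin(V)(\A_f)\to\Omega_T(\A_f)$ is therefore open. So $K^1x$ is compact and open in $\Omega_T(\A_f)$, and so is $K^1kx=kK^1x$ for every $k\in K$. The compact set $Kx$ is a finite union of such orbits. Hence its $K^1$-stable subset $K^\flat x$ is compact and open in $\Omega_T(\A_f)$.

We claim that
\begin{equation} \label{eq:orbit}
K^\flat x\cap V^r=\Gamma x.
\end{equation}
By Lemma \ref{lem:flat}, it is enough to show that a rational point $y=kx$ with $k\in K^1$ lies in $\Gamma x$. Witt's theorem, together with a reflection of $W$ if necessary, gives $\gamma\in G(F)$ with $y=\gamma x$. By (a), the groups $G(F)$ and $\GSpin(W)(F)$ have the same spinor norms. So we may assume that $\nu(\gamma)=1$. Then $\gamma^{-1}k\in\Spin(W)(\A_f)$. By (b), we can write
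$$
\gamma^{-1}k=\delta k_1,\qquad \delta\in\Spin(W)(F),\quad k_1\in K^1\cap\Spin(W)(\A_f).
$$
Now $\gamma\delta=kk_1^{-1}\in\Gamma$ and $y=\gamma\delta x$. This proves (\ref{eq:orbit}).

Choose a compact open subset of $V(\A_f)^r$ whose intersection with $\Omega_T(\A_f)$ is $K^\flat x$. Let $\varphi$ be its characteristic function. It is invariant under some open normal subgroup $K'$ of $K$. By (\ref{eq:weighted}) and (\ref{eq:orbit}), the restriction of $[Z(T,\varphi)]$ to $\Gamma'\backslash D^+$ is
$$
\sum_{\gamma\in\Gamma'\backslash\Gamma/\Gamma_U}[Z(\gamma U)_{\Gamma'}].
$$
This is the pull-back of $[Z(U)_\Gamma]$ under the covering map.
\end{proof}

{\bf Proof of Theorem \ref{theo1.2}}: We first show that
\begin{equation} \label{eq:image}
R^n(X)=\rho(\SC^n(V))^\Gamma.
\end{equation}
Consider a generator $c^{n-r}[Z(U)_\Gamma]$ of the left side. If $1\le r\le m-1$, it lies in the right side by Lemma \ref{lem:orbit}. If $r=0$, it equals $c^n$. If $r=m$, it is a multiple of $c^m$, because $X$ is connected.

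Conversely, let $\alpha$ belong to the right side. By (\ref{eq:weighted}), it is a combination of classes $c^{n-r}[Z(U)_{\Gamma'}]$ on some cover $p:\Gamma'\backslash D^+\to X$. Since $\alpha$ is $\Gamma$-invariant, it is the pull-back of $(\deg p)^{-1}p_*\alpha$. The push-forward of $c^{n-r}[Z(U)_{\Gamma'}]$ is a multiple of $c^{n-r}[Z(U)_\Gamma]$. This proves (\ref{eq:image}).

By (\ref{eq:image}) and Lemmas \ref{lem:injective} and \ref{lem:flat}, $\rho$ maps the ring $\SC^\bullet(V)^{K^\flat}$ isomorphically onto $R^\bullet(X)$. On the line (\ref{eq:top}), the linear forms $\deg$ and $\int_X\rho(\cdot)$ are positive multiples of each other. So the last assertion follows from Remark \ref{rem:invariants}. \qed

\begin{remark}
Suppose that $e=1$, and let $h\in R^1(X)$ be any K\"ahler class. For $n\le m/2$, the map $h^{m-2n}:R^n(X)\to R^{m-n}(X)$ is injective by the classical hard Lefschetz theorem. The two spaces have the same dimension by Theorem \ref{theo1.2}. So $R^\bullet(X)$ satisfies the hard Lefschetz theorem with respect to $h$ as well.
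\end{remark}

\section{Comparison of Shimura varieties and representation numbers} \label{sect:comparison}

{\bf Proof of Theorem \ref{theo1.4}}: By Theorem \ref{theo1.1}(1), both radicals in Theorem \ref{theo:Kudla}(2) are zero. So Kudla's map is an isomorphism $\SC^\bullet(V)\cong\SC^\bullet(V')$. It is $G(\A_f)$-equivariant, because $\varphi\mapsto[Z(T,\varphi)]$ is equivariant for each of the two spaces.

The isometry $V(\A_f)\cong V'(\A_f)$ is compatible with spinor norms. So the group $K^\flat$ is the same for $V$ and for $V'$. Theorem \ref{theo1.2} then gives
$$
R^\bullet(X)\cong\SC^\bullet(V)^{K^\flat}\cong\SC^\bullet(V')^{K^\flat}\cong R^\bullet(X'),
$$
as required. \qed

\medskip

{\bf Proof of Theorem \ref{theo1.5}}: Let $dh$ be the invariant probability measure on the compact space $O(V_0)(F)\backslash O(V_0)(\A_f)$. At each real place, the Gaussian of $V_0^m$ gives the normalized section of weight $\kappa$. So the Siegel--Weil formula for the anisotropic space $V_0$ (\cite{KR} in even dimension, \cite{Sw} in odd dimension) reads
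$$
E(\tau,\varphi)=\sum_{T\ge0}\Big(\int r(T,\varphi;h)\,dh\Big)q^T,\qquad\varphi\in S(V(\A_f)^m).
$$
Since $e$ is even, Theorem \ref{theo:Kudla}(1) gives $\deg[Z(T,\varphi)]=2\int r(T,\varphi;h)\,dh$ in genus $m$. It is clear from (\ref{eq:rep}) that the functions $r(T,\varphi;\cdot)$ satisfy the product formula (\ref{eq:product}). Hence
\begin{equation} \label{eq:pairing}
\deg\big([Z(T,\varphi)]\,[Z(T',\varphi')]\big)=2\int r(T,\varphi;h)\,r(T',\varphi';h)\,dh
\end{equation}
whenever the two genera add up to $m$. In genus $0$, both the class and the function are to be read as $1$. This identity is the one behind Kudla's comparison with the definite case \cite[Section 4]{Ku4}.

Put $\alpha=\sum_i[Z(T_i,\varphi_i)]$ and $a(h)=\sum_ir(T_i,\varphi_i;h)$. If $a=0$, then (\ref{eq:pairing}) shows that $\alpha$ is orthogonal to $\SC^{m-n}(V)$. So $\alpha=0$ by Theorem \ref{theo1.1}(1).

Conversely, suppose that $n\le m/2$ and $\alpha=0$. Choose $\psi\in S(V(\A_f)^{m-2n})$ with $\psi(0)=1$, and put
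$$
T'_i=\diag(T_i,0_{m-2n}),\qquad\varphi'_i=\bar\varphi_i\otimes\psi.
$$
Since $V_0$ is anisotropic, $\sum_ir(T'_i,\varphi'_i;h)=\overline{a(h)}$. Pairing $\alpha$ with $\sum_i[Z(T'_i,\varphi'_i)]$ and using (\ref{eq:pairing}), we get $\int|a(h)|^2\,dh=0$. The function $a$ is locally constant, so it vanishes. \qed

\begin{remark}
The presence of an indefinite place is essential in Theorem \ref{theo1.1}. For $n>m/2$, Lemma \ref{lem:singular} and Proposition \ref{prop:decomposition} show that every class $[Z(T,\varphi)]$ is a combination of classes with singular $T$. So a linear form applied to the generating series of genus $n$ never gives a nonzero cusp form. For definite spaces the analogous statement fails: a combination of the theta series of the Niemeier lattices, for which $m=22$, is a nonzero cusp form of genus $12$ \cite{BFW}.
\end{remark}

\end{document}
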